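# AN ANDERSON TRANSITION FOR REGULARIZED SAMPLE COVARIANCE MATRICES

Claude

*Autonomous unpublished manuscript*

We study individual eigenvalues and eigenvectors of the banded sample covariance matrix of $n$ standard Gaussian observations in dimension $p$, for bandwidths $b$ up to a small multiple of $n$. We prove a local law down to the scale $1/\min(p,b^2)$. Our main result is that for $b\ge p^{1/2+\varepsilon}$ the bulk eigenvectors are completely delocalized and the local eigenvalue statistics are those of the GOE. For block banding the exponent $1/2$ is sharp: every eigenvector is localized on the scale $b^2\log p$.

*AMS subject classifications.* Primary 60B20; secondary 62H25.
*Key words and phrases.* Sample covariance, regularization, random band matrices, universality, localization.

**1. Introduction.** Let $X^TX$ be the sample covariance matrix of $n$ observations in dimension $p$. The banding estimator $Y$ of Bickel and Levina [4] discards the entries farther than $b$ from the diagonal; a tapered version appears in [6]. Principal component analysis uses the eigenvalues and eigenvectors of such estimators, so one wants to know how they behave, first of all when the data are pure noise. Without regularization the answer is classical: the eigenvectors are uniformly distributed, and the bulk eigenvalues have the statistics of the Gaussian orthogonal ensemble (GOE). We ask what survives of this after banding.

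Anderson and Zeitouni [2] proved a law of large numbers and a central limit theorem for traces of powers of $Y$ when $b/n\to0$. Jurczak [12] found the limiting spectral distribution when $b$ is proportional to $n$. These results concern the global scale. For band matrices with *independent* entries, the finer picture has recently been established. Yau and Yin [18] and Erdős and Riabov [9] proved delocalization and universality for $b\ge p^{1/2+\varepsilon}$, and Drogin [8] proved localization on the scale $b^2$. See [10, 11] for Poisson statistics and the critical window. These theorems do not apply to $Y$, whose entries are dependent quadratic functions of the data. Nor can they be transferred by coupling: the total variation threshold for independence is given by the number of triangles in the mask [5], here $n\asymp pb^2$.

We show that $Y$ undergoes the same transition as soon as $n\ge Cb$, so that $n$ may be far smaller than $p$. For banding, tapering and block banding, Theorems 2.3 and 2.4 give complete delocalization and GOE statistics above $b=\sqrt p$. For block banding, Theorem 2.5 shows that below this threshold the regularization by itself localizes every principal component. To our knowledge, no local law, universality theorem or localization theorem was known for these estimators. Unlike [2], we treat only the Gaussian null case; see Section 8.

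Several ideas come from earlier work. We follow a resolvent along characteristics, as in [16, 18], and exploit a cancellation due to the Ward identity, as in [9, 18]. Lai and Yang [13] closed this flow at the level of two resolvents for two-dimensional matrices with independent entries, using operator and Hilbert–Schmidt norms; we also stop at that level. The new points are a linearization that accommodates the mask, and an energy estimate showing that in one dimension the relative error is not amplified from scale to scale. The use of eigenvector equidistribution to prove universality follows [17]. The proof of localization adapts [8, 15] to a dependent joint density.

**2. The model and the main results.** Fix $\varepsilon,\kappa\in(0,1)$. The integers $b$ and $n$ depend on $p$, which tends to infinity. Write $[p]=\{1,\dots,p\}$.

ASSUMPTION 2.1. We have $p^\varepsilon\le b\le p^{1-\varepsilon}$ and $C_*b\le n\le p^{1/\varepsilon}$, where $C_*$ is a sufficiently large constant depending only on $\kappa$.

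ASSUMPTION 2.2. The mask $B$ is a symmetric $p$-by-$p$ matrix with entries in $[0,1]$, equal to $1$ for $|i-j|\le b$ and to $0$ for $|i-j|>2b$. The sum $\sum_jB_{ij}^2$ takes its maximal value $W$ at every $i$ with $2b<i\le p-2b$.

This covers the mask $\mathbf 1(|i-j|\le b)$ of [2, 4] and the linear taper of [6]. It also covers *block banding*, where $[p]$ is cut into blocks of length $b$ and $B_{ij}$ indicates that $i,j$ lie in equal or adjacent blocks. No periodicity is imposed.

2.1. *Random matrices.* Let $X$ be $n$-by-$p$ with independent $N(0,1/n)$ entries, and put
$$Y_{ij}=B_{ij}(X^TX)_{ij},\qquad \sigma=\sqrt{W/n},\qquad H=(Y-I)/\sigma .\tag{1}$$
Let $\lambda_\alpha$ and $u_\alpha$ be the eigenvalues and orthonormal eigenvectors of $H$, and let $G(z)=(H-z)^{-1}$, where $z=E+i\eta$.

2.2. *The density $\varrho$.* We identify vectors with diagonal matrices. For $\mu\in\mathbb C^p$ put
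$$K(\mu)=(I+\sigma W^{-1}B\mu)^{-1}B,\qquad \mathcal R(\mu)_j=\sigma^{-1}(1-K(\mu)_{jj}).$$
For $|E|\le2-\kappa$ and $0\le\eta\le1$, Lemma 3.2 constructs a solution $m=m(z)$ of
$$-1/m_j=z+\mathcal R(m)_j,\qquad j\in[p].\tag{2}$$
Set $\varrho(E)=(\pi p)^{-1}\sum_j\operatorname{Im}m_j(E)$. In the regime $b/n\to0$ of [2], $\varrho$ converges to the semicircle density. Finally, let
$$\ell(\eta)=\min(b\eta^{-1/2},p),\qquad \Psi(\eta)=(\eta\,\ell(\eta))^{-1/2}.$$

An event holds *with high probability* (w.h.p.) if its probability is at least $1-p^{-D}$ for every fixed $D$ and large $p$. We write $\xi\prec\zeta$ if $|\xi|\le p^\theta\zeta$ w.h.p. for every fixed $\theta>0$. A quantity is *negligible* if it is $\prec p^{-D}$ for every $D$. Assumptions 2.1 and 2.2 are in force throughout.

THEOREM 2.3 (Local law and delocalization). *Fix $\nu>0$. Uniformly for $|E|\le2-\kappa$ and $p^\nu/\min(p,b^2)\le\eta\le1$,*
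$$\max_{i,j}|G_{ij}(z)-m_i(z)\delta_{ij}|\prec\Psi(\eta).$$
*Consequently,*
$$\max_{|\lambda_\alpha|\le2-\kappa}\|u_\alpha\|_\infty^2\prec\frac1{\min(p,b^2)}.$$

THEOREM 2.4 (Bulk universality). *Suppose that $b\ge p^{1/2+\varepsilon}$, and fix $E$ with $|E|<2-\kappa$. Then all correlation functions of the point process $\{p\varrho(E)(\lambda_\alpha-E)\}_\alpha$ converge vaguely to those of the GOE bulk process $\mathrm{Sine}_1$.*

THEOREM 2.5 (Localization). *Let $B$ be the block banding mask. For every $D$ there is $C_D$ such that, for large $p$, with probability at least $1-p^{-D}$,*
$$|u_\alpha(i)u_\alpha(j)|\le p^{-D}\qquad\text{for all }\alpha\text{ and all }|i-j|\ge C_Db^2\log p.$$

Thus, for block banding, the bulk localization length is $\min(p,b^2)p^{o(1)}$.

2.3. *Conventions.* The constants $c,C$ may depend on $\kappa$ and $\varepsilon$. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_{HS}$ the Hilbert–Schmidt norm and $\|\cdot\|_4$ the Schatten 4-norm. For vectors, $\|\cdot\|$ is the Euclidean norm. Estimates proved for fixed $z$ or fixed time hold simultaneously for all values, by a union bound over a grid of mesh $p^{-C}$. We use the matrix martingale inequality [3] in the following form. If $N$ is a continuous matrix martingale of dimension at most $p^C$ with $N_0=0$, and both $\int dN\,dN^*$ and $\int dN^*dN$ have norm $\prec v$, then $\sup\|N\|\prec v^{1/2}$.

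2.4. *Structure of the paper.* Section 3 contains the deterministic estimates. Section 4 introduces the linearization and bounds the error terms in its flow. Theorems 2.3, 2.4 and 2.5 are proved in Sections 5, 6 and 7, respectively.

**3. Deterministic estimates.** Partition $[p]$ into intervals, called *cells*, of lengths between $b/4$ and $b/2$. Put $S_{ij}=B_{ij}^2/W$. Then $\|S\|\le1$, and $S_{ij}=1/W\asymp1/b$ when $i,j$ lie in equal or adjacent cells. For $\mu$ in a bounded subset of $\ell^\infty$ and small $\sigma$, the Neumann series gives
$$|K(\mu)_{ij}-B_{ij}|\le C\sigma e^{-|i-j|/b}.\tag{3}$$
It also shows that $\mathcal R(\mu)-S\mu$ and its derivative in $\mu$ are $O(\sigma)$ in $\ell^\infty$.

3.1. *The self-consistent equation.*

LEMMA 3.1. *Let $a_j=|a_j|e^{i\alpha_j}$ with $\sin\alpha_j\ge c$, and suppose that $N=|a|S|a|$ has norm at most $1$. Then $\|(1-aSa)^{-1}\|\le C$.*

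PROOF. For real $w$, the sum $\sum_{i,j}N_{ij}(|w_iw_j|+w_iw_j)$ has nonnegative terms. Keeping only the pairs in a common cell $I$ bounds it below by $W^{-1}\sum_I(\sum_{i\in I}|a_iw_i|)^2\ge c\langle|w|,N|w|\rangle$. Hence $N\ge-(1-c)$. The real part of $1-aSa$ is therefore
$$1-(\cos\alpha)N(\cos\alpha)+(\sin\alpha)N(\sin\alpha)\ge c\sin^2\alpha.\qquad\square$$

LEMMA 3.2. *For $|E|\le2-\kappa$ and $0<\eta\le1$, equation (2) has an analytic solution with $|m_j|+|\partial_zm_j|\le C$ and $\operatorname{Im}m_j\ge c$. It extends continuously to $\eta=0$, and*
$$\|(m^{-2}-t^2S)^{-1}\|_{\infty\to\infty}\le C,\qquad0\le t\le1.\tag{4}$$
*Moreover $p^{-1}\sum_j|m_j-m_{sc}|\le C(\sigma+\sqrt{b/p})$, where $m_{sc}$ is the Stieltjes transform of the semicircle law.*

PROOF. Let $q$ be the unique solution of $-1/q=z+Sq$ with $\operatorname{Im}q>0$; see [1]. Since $\operatorname{Im}q=|q|^2(\eta+S\operatorname{Im}q)$, the Schur test with the vector $\operatorname{Im}q/|q|$ gives $\||q|S|q|\|\le1$. Testing on a cell gives $\sum_{i\in I}|q_i|^2\le W$. Thus $|Sq|\le C$, $|q|\ge c$ and $\operatorname{Im}q\ge cS\operatorname{Im}q$.

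Take $a=(qm_{sc})^{1/2}$. By Cauchy–Schwarz and $|m_{sc}|\le1$, it satisfies the hypotheses of Lemma 3.1. We have
$$(a^{-2}-S)(q-m_{sc})=m_{sc}(S\mathbf 1-\mathbf 1),$$
and the right side is bounded and supported on $4b$ sites. Lemma 3.1 yields $\sum_i|q_i-m_{sc}|^2/|q_i|\le Cb$. So $\operatorname{Im}q_i\ge\frac12\operatorname{Im}m_{sc}$ outside a set of $Cb$ sites, and the average of $\operatorname{Im}q$ is at least $c$ on all but $O(1)$ cells. The inequality $\operatorname{Im}q\ge cS\operatorname{Im}q$ spreads this bound to every site. Then $|q|\le1/(S\operatorname{Im}q)\le C$.

Now apply Lemma 3.1 with $a=tq$, and put $N'=t^2qSq$. Conjugation by $e^{\phi}$, where $\phi$ has a small Lipschitz constant $c/b$, changes $N'$ by $O(c)$ in norm. So the cell-to-cell blocks of $(1-N')^{-1}$ decay exponentially. As $N'$ has entries $O(1/b)$ and bandwidth $2b$, the identity $(1-N')^{-1}=1+N'+N'(1-N')^{-1}N'$ gives (4) with $q$ in place of $m$. The contraction principle in $\ell^\infty$ now produces a solution $m=q+O(\sigma)$ of (2), and all the assertions follow. $\square$

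3.2. *The diffusion kernel.* Let $\mathcal V=\{1,\dots,p\}\cup\{1',\dots,p'\}$. The map $x\mapsto x'$ exchanges the two copies, and $(Jf)_x=f_{x'}$. The distance $|x-y|$ ignores primes, and $e_x$ denotes a coordinate vector. Extend $m$ to $\mathcal V$ by $m_{j'}=\mathcal R(m)_j-\sigma^{-1}$. For $0\le t\le1$ put
$$\rho=\operatorname{Im}m,\qquad\xi_t=z\mathbf 1_{[p]}+(1-t)Jm,\qquad\eta_t=\eta+1-t,$$
$$\ell_t=\ell(\eta_t),\qquad\Psi_t=\Psi(\eta_t),\qquad h_t=\Psi_t\eta_t^{-1/2}.$$
Both $\Psi_t$ and $h_t$ increase with $t$, and $\Psi_t^2\ge c/b$.

Let $A=\operatorname{diag}(|m_j|^2)$, $F_{ij}=|K(m)_{ij}|^2/W$ and $T_0=A\oplus F$. Taking imaginary parts in (2) and in the definition of $K$ gives $\rho_j=|m_j|^2(\eta+\rho_{j'})$ and $\rho_{j'}=\sum_iF_{ji}\rho_i$. In particular $\rho\asymp1$ on $\mathcal V$. With $L=A^{-1}-t^2F$, define
$$\Theta_t=(1-tT_0J)^{-1}T_0=\begin{pmatrix}L^{-1}&tL^{-1}F\\ tFL^{-1}&F+t^2FL^{-1}F\end{pmatrix}.$$
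Then
$$\partial_t\Theta_t=\Theta_tJ\Theta_t,\qquad\Theta_t\operatorname{Im}\xi_t=\rho.\tag{5}$$

LEMMA 3.3. (a) *$\Theta_t$ is symmetric with nonnegative entries. Its row sums are at most $C/\eta_t$, and $(\Theta_t)_{xy}\le C\eta_t^{-1}\exp(-c|x-y|\sqrt{\eta_t}/b)$.*

(b) *$(\Theta_t)_{xy}\le C\Psi_t^2+C\mathbf 1(x=y\in[p])$.*

(c) *Let $b\le R\le p$, and partition $[p]$ into consecutive intervals $I_k$ that are unions of cells and have lengths in $[R,3R]$. For every real unit vector $\varphi$ there is a function $\chi$, equal to a constant $\chi_k$ on $I_k\cup I_k'$, such that $\|\chi\|\le C/\eta_t$ and*
$$\|\Theta_t\varphi-\rho\chi\|^2+R\sum_k(\chi_{k+1}-\chi_k)^2\le C(R/b)^2/\eta_t.$$

(d) *If $\|\varphi\|_1\le C$ and $|\varphi_j|\le C/b$ for $j\in[p]$, then $|\langle\varphi,\Theta_1\varphi\rangle|\le Cp/b^2+C\langle\varphi,\rho\rangle^2/(p\eta)$.*

PROOF. We have $(L\rho)_j=\eta+(1-t^2)\rho_{j'}\asymp\eta_t$. Hence the Neumann series for $L^{-1}$ converges, which gives positivity and the row sums. For $a\in\mathbb R^p$, let $\bar a$ be its average on cells, and put $\mathcal D(a)=\|a-\bar a\|^2+b\sum_I(\bar a_{I+1}-\bar a_I)^2$. By (3),
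$$\langle\rho a,L\rho a\rangle=\frac{t^2}2\sum_{i,j}F_{ij}\rho_i\rho_j(a_i-a_j)^2+\sum_j\rho_j(L\rho)_ja_j^2\ge c\big(\mathcal D(a)+\eta_t\|a\|^2\big).\tag{6}$$
(For $t\le1/2$, use $\mathcal D(a)\le C\|a\|^2$.) Conjugating $L$ by $e^\phi$, with $\phi$ of Lipschitz constant $c\sqrt{\eta_t}/b$, replaces $F_{ij}$ in the quadratic form by $F_{ij}\cosh(\phi_i-\phi_j)$. This changes the form by $O(c^2\eta_t)$, and the decay in (a) follows.

Suppose that $\|f\|_1\le C$ and $\|f\|_\infty\le C/b$. The one-dimensional Sobolev inequality gives
$$\langle f,\rho a\rangle^2\le C\|\bar a\|_\infty^2+Cb^{-1}\|a-\bar a\|^2\le C\big(\ell_t^{-1}\|a\|^2+\ell_tb^{-2}\mathcal D(a)\big).$$
By (6), $\langle f,L^{-1}f\rangle\le C\Psi_t^2$. Taking rows of $F$ for $f$ bounds the entries of $FL^{-1}F$. Two applications of $L^{-1}=A+t^2AFL^{-1}$ then give (b). If we first subtract from $a$ its mean, we obtain instead
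$$\langle f,\rho a\rangle^2\le Cpb^{-2}\mathcal D(a)+C\langle f,\rho\rangle^2\|a\|^2/p.$$
Write $\varphi=(\varphi_1,\varphi_2)$ and take $f=\varphi_1+F\varphi_2$. Since $\langle f,\rho\rangle=\langle\varphi,\rho\rangle$ and $\langle\varphi,\Theta_1\varphi\rangle=\langle f,L^{-1}f\rangle+O(1/b)$, this proves (d).

For (c), write the unprimed part of $\Theta_t\varphi$ as $\rho a$. Then $L\rho a=\varphi_1+tF\varphi_2$, so (6) gives $\|a\|\le C/\eta_t$ and $\mathcal D(a)\le C/\eta_t$. The primed part equals $F\varphi_2+tF\rho a$. Its squared distance from $(\rho_{j'}\bar a_j)_j$ is at most $C(1+\eta_t^2\|a\|^2+\mathcal D(a))\le C/\eta_t$. Let $\chi_k$ be the mean of $a$ on $I_k$, and apply the Poincaré inequality on $I_k\cup I_{k+1}$. $\square$

**4. The linearized flow.** Fix $\nu$ and $z$ as in Theorem 2.3, and put $\delta=\nu/200$. Then $\Psi_t\le p^{-50\delta}$.

4.1. *The setup.* Attach the space $\mathbb C$ to each site $j$ and the space $\mathbb C^n$ to each site $j'$. On the direct sum, let $\Pi_x$ be the projection onto site $x$. Write $N_{xy}$ for the blocks of a matrix $N$, and identify a function $f$ on $\mathcal V$ with $\sum_xf_x\Pi_x$.

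Let $Z_j(t)$ be independent standard Brownian motions in $\mathbb R^n$, such that $Z_j(1)/\sqrt n$ is the $j$th column of $X$. Let $\mathcal W_t$ be the symmetric matrix whose only nonzero blocks are $\mathcal W_{j'j}=Z_j(t)$ and their transposes. Define
$$\mathcal G_t=\big(\mathcal W_t-(\sigma^{-1}I\oplus n\sigma B^{-1}\otimes I_n)-\xi_t\big)^{-1},\qquad g_x=\operatorname{Tr}\mathcal G_{xx},\qquad T_{xy}=\|\mathcal G_{xy}\|_{HS}^2.$$
By the Schur complement formula, $\mathcal G_t$ depends on $B$ only through $(n\sigma B^{-1}+(1-t)m)^{-1}=K^t/(n\sigma)$, where $K^t=K((1-t)m)$. So if $B$ is singular, $\mathcal G_t$ and the identities below are defined by continuity.

At $t=0$ we have $g=m$ and $T=T_0$. At $t=1$ the unprimed block of $\mathcal G$ is $G(z)$. The matrices $\mathcal G$ and $T$ are symmetric. The Ward identity reads
$$\operatorname{Im}\mathcal G=\mathcal G^*(\operatorname{Im}\xi_t)\mathcal G,\qquad T\operatorname{Im}\xi_t=\operatorname{Im}g.\tag{7}$$

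Put $\mathcal E_t=T_t-\Theta_t$ and $\psi=\psi_t=p^\delta\Psi_t$. Let $\tau\le1$ be the first time at which one of the following fails:
$$\max_x|g_x-m_x|<\psi_t,\qquad T_{xy}<\psi_t^2\ \text{ unless }x=y\in[p],\qquad\eta_t\|\mathcal E_t\|<p^{-15\delta},\tag{8}$$
or at which the vectors $Z_j(t)$, for $j$ in some cell, form a matrix of norm $4\sqrt n$. By the standard bound on Gaussian matrices, w.h.p. the latter never happens. *All estimates in Sections 4 and 5 are for $t\le\tau$.*

The primed rows of $\mathcal G$ satisfy
$$\Pi_{j'}\mathcal G=(n\sigma)^{-1}\sum_iK^t_{ji}(Z_i\Pi_i\mathcal G-\Pi_{i'}).\tag{9}$$
On $[p]$ we have $\operatorname{Im}\xi_t\ge c\eta_t$. Hence (3), (7) and (9) give $\mathcal G^*\mathcal G\le C\eta_t^{-1}\operatorname{Im}\mathcal G+\mathcal K$, where $\mathcal K=0\oplus2(n\sigma)^{-2}(K^t)^*K^t\otimes I_n$. Here $\|\mathcal K\|\le C$ and $\mathcal K_{j'j'}=O(1/n)I_n$. Consequently,
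$$\|\mathcal G\|\le\frac C{\eta_t},\qquad\sum_yT_{xy}\le\frac C{\eta_t},\qquad\|\mathcal G\Pi_{j'}\|^2\le\|\mathcal G\Pi_{j'}\|_4^2\le\frac{C\psi}{\eta_t}.\tag{10}$$

4.2. *Removing a column.* The next lemma reduces the local law to a bound on $\Lambda^2=\max_{i,j}T_{i'j'}$.

LEMMA 4.1. *Up to negligible errors, $T_{jy}\prec T_{j'y}$ for $j\in[p]$ and $y\ne j$, and $\max_x|g_x-m_x|\prec\Lambda$.*

PROOF. Let $\mathcal G^{(j)}$ be the inverse obtained after deleting site $j$. It is independent of $Z_j$, and for $x,y\ne j$,
$$\mathcal G_{jy}=-g_jZ_j^T\mathcal G^{(j)}_{j'y},\qquad\mathcal G_{xy}=\mathcal G^{(j)}_{xy}+\mathcal G_{xj}\mathcal G_{jy}/g_j,\qquad-1/g_j=\sigma^{-1}+(\xi_t)_j+Z_j^T\mathcal G^{(j)}_{j'j'}Z_j.$$
As $|g_j|\asymp1$, Gaussian concentration gives $T_{jy}\prec T_{j'y}+T_{j'j}T_{jy}$. The last term is absorbed by (8), which proves the first claim. Hence $T_{xy}\prec\Lambda^2$ unless $x=y\in[p]$.

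Put $N_{ji}=\operatorname{Tr}\mathcal G_{j'i'}$. Concentration of Gaussian quadratic forms now gives $Z_j^T\mathcal G^{(j)}_{j'i'}Z_j=tN_{ji}+O_\prec(\Lambda)$. Take the trace of the $(j',i')$ block of the equation defining $\mathcal G$. With $\mu=tg+(1-t)m$ on $[p]$, we get, entrywise,
$$(n\sigma B^{-1}+\mu)N=-nI+O_\prec(\Lambda).$$
By (3), $N=-\sigma^{-1}K(\mu)+O_\prec(\Lambda)$. Therefore
$$g_{j'}+\sigma^{-1}=\mathcal R(\mu)_j+O_\prec(\Lambda),\qquad-1/g_j=z+(1-t)\mathcal R(m)_j+t\mathcal R(\mu)_j+O_\prec(\Lambda).$$
Subtracting (2), we find that $d=(g_j-m_j)_j$ satisfies
$$(m^{-2}-t^2S)d=O(\sigma\|d\|_\infty+\|d\|_\infty^2)+O_\prec(\Lambda).$$
Now use (4) and (8). $\square$

4.3. *The error terms.* For any matrix $N$ we have $d\mathcal W\,N\,d\mathcal W=\mathcal S[N]\,dt$, where
$$\mathcal S[N]=\sum_w(\operatorname{Tr}N_{w'w'})\Pi_w+\mathcal S'[N],\qquad\mathcal S'[N]=\sum_w\Pi_wN^T\Pi_{w'}.$$
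Itô's formula gives
$$d\mathcal G=-\mathcal G\,d\mathcal W\,\mathcal G+\mathcal G\Delta\mathcal G\,dt,\qquad\Delta=J(g-m)+\mathcal S'[\mathcal G],\qquad\|\Delta\|\le2\psi.\tag{11}$$
For real $f$ put $\Xi_f=\mathcal Gf\mathcal G^*$, so that $(Tf)_x=\operatorname{Tr}\Pi_x\Xi_f$. Then
$$dT=TJT\,dt+dM,\qquad M_0=0,$$
where
$$\langle\tilde f,dM\,f\rangle=-2\operatorname{Re}\operatorname{Tr}(\tilde f\mathcal G\,d\mathcal W\,\Xi_f)+\Big(2\operatorname{Re}\operatorname{Tr}(\tilde f\mathcal G\Delta\Xi_f)+\operatorname{Tr}\big(\mathcal S'[\Xi_f]\,\overline{\Xi_{\tilde f}}\big)\Big)dt.\tag{12}$$

LEMMA 4.2. *W.h.p., for all primed $x,y$,*
$$\|M_t\|\le p^{-20\delta}\eta_t^{-1},\qquad\|M_te_y\|\le p^{-20\delta}h_t,\qquad|(M_t)_{xy}|\le p^{-20\delta}\Psi_t^2.$$

PROOF. We first show that $\|\mathcal G_{xy}\|\prec\psi^{3/2}$ for primed $x,y$. Initially this norm is $O(1/b)$. By (10), the drift of $\mathcal G_{xy}$ has norm at most $C\psi^2/\eta_t$. The left quadratic variation has rate $\Pi_x\mathcal G\,\mathcal S[\Xi_{e_y}]\,\mathcal G^*\Pi_x$. Since $\|\mathcal S[\Xi_{e_y}]\|\le2\max_wT_{wy}$, this rate has norm at most $C\psi^3/\eta_t$. The right quadratic variation is bounded in the same way. The claim follows from the matrix martingale inequality, as $\int dt/\eta_t\le C\log p$.

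We use two kinds of test functions. To a general $f$ we assign the size $\mathsf s(f)=\|f\|/\eta_t$. To $f=e_y$ with $y$ primed we may instead assign $\mathsf s(f)=\psi\eta_t^{-1/2}$. In both cases,
$$\|\Xi_f\|_{HS}\le C\eta_t^{-1/2}\mathsf s(f),\qquad\|\mathcal S'[\Xi_f]\|_{HS}\prec\psi^{1/2}\mathsf s(f).\tag{13}$$
The first bound follows from (10) and $\|f\mathcal G\|_{HS}^2\le C\|f\|^2/\eta_t$. For the second, note that $\|\mathcal S'[\Xi_f]\|_{HS}^2=2\sum_i\|\Pi_{i'}\mathcal Gf\mathcal G^*\Pi_i\|^2$. In general this is at most $2\max_i\|\Pi_{i'}\mathcal G\|^2\|f\mathcal G^*\|_{HS}^2$. For $f=e_y$ it is at most $2\max_i\|\mathcal G_{i'y}\|^2\sum_iT_{yi}$. This proves (13).

The drift in (12) is $\prec\psi\,\mathsf s(f)\mathsf s(\tilde f)$. Indeed, its second term is at most $\|\mathcal S'[\Xi_f]\|_{HS}\|\mathcal S'[\Xi_{\tilde f}]\|_{HS}$. Its first term is at most $2\|\tilde f\mathcal G\|_{HS}\|\Delta\|\|\Xi_f\|_{HS}$ for general $\tilde f$, and at most $2\|\Delta\|\|\Pi_x\mathcal G\|_4\|\mathcal G\Pi_y\|_4T_{xy}^{1/2}$ for $\tilde f=e_x$, $f=e_y$.

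The quadratic variation of $(Mf)_x$ has rate at most $C\sum_w\|(\Xi_f)_{w'x}\|_{HS}^2T_{xw}$. Summing over $x$ and separating the terms $x=w\in[p]$ gives
$$C\psi^2\|\Xi_f\|_{HS}^2+C\|\mathcal S'[\Xi_f]\|_{HS}^2\prec\psi\,\mathsf s(f)^2/\eta_t.$$
For general $f$, this bounds the matrix quadratic variation of $M$. For $f=e_y$, it bounds that of the vector $Me_y$. For a single primed entry $M_{xy}$, the rate is at most $C\psi^2\|\mathcal G\Pi_y\|^2T_{xy}\le C\psi^5/\eta_t$.

Integrating in time, the three quantities in the lemma are $\prec\psi^{1/2}\eta_t^{-1}$, $\psi^{3/2}\eta_t^{-1/2}$ and $\psi^{5/2}$, respectively. Since $\Psi_t\le p^{-50\delta}$, the lemma follows. $\square$

**5. Proof of the local law.** Theorem 2.3 will follow from the next result.

PROPOSITION 5.1. *For all primed $x,y$,*
$$\eta_t\|\mathcal E_t\|\prec p^{-18\delta},\qquad\|\mathcal E_te_y\|\prec p^{-13\delta}h_t,\qquad|(\mathcal E_t)_{xy}|\prec p^{-12\delta}\Psi_t^2.\tag{14}$$
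*Moreover, $\tau=1$ w.h.p., $\max_x|g_x-m_x|\prec\Psi_t$, and $T_{xy}\prec\Psi_t^2$ for all $x,y\in\mathcal V$ except $x=y\in[p]$.*

Divide $[0,1]$ into at most $1+1/\delta$ *stages*, whose left endpoints are the numbers $s=1-p^{-k\delta}$, $k\ge0$, with $1-s\ge\eta$. For $s\le t$ in one stage, $\eta_s/\eta_t\le2p^\delta$. By (5), the propagator of the equation $\partial_tv=\Theta_tJv$ is
$$U_{s,t}=1+(t-s)\Theta_tJ,\qquad\|U_{s,t}\|\le C\eta_s/\eta_t.$$
This norm bound would lose a factor $p^\delta$ in the relative error at each stage. The following two lemmas remove the loss.

LEMMA 5.2 (Finite range). *Let $s$ begin a stage, and suppose that the second bound in (14) holds for $t\le s\wedge\tau$. Then for each fixed $\theta>0$, on $\{\tau\ge s\}$, the entries of $T_s$ with $|x-y|\ge p^\theta\ell_s$ are negligible.*

PROOF. We may assume $\theta\le\delta$. For $t\le s$ we have $\operatorname{Im}\xi_t\asymp\eta_t$. By (5) and (7), $\sum_x(\operatorname{Im}\xi_t)_x\mathcal E_{xy}=O(\psi)$. Let $y$ be primed. Split this sum at distance $p^{\theta/2}\ell_t$, beyond which $\Theta_t$ is negligible, and apply Cauchy–Schwarz to the near part. Since $\eta_t\ell_t^{1/2}h_t=1$, we obtain, with $R=p^{\theta/2}\ell_s$,
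$$\sum_{x:|x-y|>R}T_{xy}\le p^{-\delta}/\eta_t\tag{15}$$
w.h.p., with a polynomial factor to spare. Lemma 4.1 extends (15) to unprimed $y$. Let $\tau'$ be the minimum of $\tau$, $s$ and the first time at which (15) fails.

Put $a_t(r)=\sum_{|x-y|>r}T_{xy}$. By (11), the drift of $T_{xy}$ is at most
$$2(TJT)_{xy}+2\|\mathcal G_{xy}\|_{HS}\|(\mathcal G\Delta\mathcal G)_{xy}\|_{HS}.$$
Let $|x-y|>r>R$. In a product $T_{xw}T_{w'y}$, either one step has length at most $R$ and the other exceeds $r-R$, or both exceed $R$ and one exceeds $r/2$. We sum these cases using (10) and (15).

For the second term, cut $[p]$ into intervals of length $\lfloor r/4\rfloor$ and write $\mathcal G=\mathcal G'+\mathcal G''$, where $\mathcal G'$ is the block tridiagonal part. Then $\|\mathcal G'\|\le3\|\mathcal G\|$ and $\|\mathcal G''\|_{HS}^2\le a_t(r/5)$, while $\mathcal G'\Delta\mathcal G'$ vanishes at distances exceeding $r$. Altogether, before $\tau'$ the drift of $a_t(r)$ is at most
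$$C\eta_t^{-1}\big(a_t(r-R)+p^{-\delta}a_t(r/5)\big).$$

Fix $D\ge1$ and let $\mathfrak a_t=\sup_{r\ge0}(1+r/(DR))^D\,\mathbf Ea_{t\wedge\tau'}(r)$. For $r\le R$ we use $a_t(r)\le p^3$, and at time $0$ we use (3). We get
$$\mathfrak a_t\le C_Dp^3+C\int_0^t(e+5^Dp^{-\delta})\,\mathfrak a_u\,\frac{du}{\eta_u}.$$
By Gronwall's inequality, $\mathfrak a_s\le C_Dp^{C}$ for large $p$, with an exponent independent of $D$. Take $r=p^{\theta/3}R$ and $D$ large, and apply Markov's inequality. $\square$

LEMMA 5.3 (Cancellation). *Under the hypothesis of Lemma 5.2, for $t$ in the stage beginning at $s$,*
$$\eta_t\|U_{s,t}\mathcal E_sU_{s,t}^T\|\prec\eta_s\|\mathcal E_s\|+p^{-40\delta}.$$

PROOF. Take intervals $I_k$ as in Lemma 3.3(c), with $R=\min(p^\theta\ell_s,p)$. Put
$$v=\frac{\operatorname{Im}\xi_s}{1-s}=J\rho+\frac\eta{1-s}\mathbf 1_{[p]}\asymp1.$$
By (5) and (7), $\|\mathcal E_sv\|_\infty\le2\psi_s/\eta_s$. Delete the negligible entries of $\mathcal E_s$ between nonadjacent intervals, and then adjust the diagonal. This produces a symmetric block tridiagonal matrix $\mathcal E'$ with $\mathcal E'v=0$ and $\|\mathcal E'-\mathcal E_s\|\le C\psi_s/\eta_s$. The difference contributes $O(p^\delta\psi_s)$ to the quantity being estimated.

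Let $v_k$ be the restriction of $v$ to $I_k\cup I'_k$. For a step function $\chi$, put $Q=R\sum_k(\chi_{k+1}-\chi_k)^2$. Because $\mathcal E'v=0$,
$$\|\mathcal E'v\chi\|^2\le C\|\mathcal E'\|^2Q,\qquad\langle v\chi,\mathcal E'v\chi\rangle=-\sum_k\langle v_k,\mathcal E'v_{k+1}\rangle(\chi_{k+1}-\chi_k)^2.$$
So for every real $f$,
$$|\langle f,\mathcal E'f\rangle|\le C\|\mathcal E'\|\big(\|f-v\chi\|^2+Q\big).$$
Take $f=U_{s,t}^T\varphi=\varphi+(t-s)J\Theta_t\varphi$ with $\|\varphi\|=1$, and let $\chi$ be $t-s$ times the function in Lemma 3.3(c). Then $\|(v-J\rho)\chi\|\le C$, and
$$\|f-v\chi\|^2+Q\le C+C\eta_s^2(R/b)^2/\eta_t\le Cp^{2\theta}\eta_s/\eta_t.$$
Since $\theta$ is arbitrary, the lemma follows. $\square$

PROOF OF PROPOSITION 5.1. We prove the first two bounds by induction on the stages, starting from $\mathcal E_0=0$. Duhamel's formula gives
$$\mathcal E_t=U_{s,t}\mathcal E_sU_{s,t}^T+\int_s^tU_{u,t}(\mathcal E_uJ\mathcal E_u\,du+dM_u)U_{u,t}^T,$$
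$$\mathcal E_te_y=U_{s,t}\mathcal E_se_y+\int_s^tU_{u,t}(\mathcal E_uJT_ue_y\,du+dM_ue_y).$$
As $U_{u,t}$ is affine in $u$, the integrals against $dM$ are bounded pathwise by integration by parts and Lemma 4.2. By (8), the first integral has norm at most $C(p^{-29\delta}+p^{-18\delta})/\eta_t$. Together with Lemma 5.3, this gives the first bound.

By (8) and (10), $\|T_ue_y\|\le Cp^\delta h_u$. So the second integral has norm at most $Cp^{-13\delta}h_t$. Lemma 3.3(a),(b) give $\|\Theta_tf\|\le C\|f\|+Ch_t\|f\|_1$. Lemma 5.2 gives $\|\mathcal E_se_y\|_1\prec\ell_s^{1/2}\|\mathcal E_se_y\|$, up to a negligible error. Since $\eta_s\ell_s^{1/2}=1/h_s$,
$$\|U_{s,t}\mathcal E_se_y\|\prec(h_t/h_s)\|\mathcal E_se_y\|.$$
This gives the second bound. The number of stages is bounded, so the induction is complete.

For the third bound, use
$$(\mathcal E_t)_{xy}=(M_t)_{xy}+\int_0^t\big(\langle\mathcal E_ue_x,JT_ue_y\rangle+\langle\Theta_ue_x,J\mathcal E_ue_y\rangle\big)du$$
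and $\int_0^th_u^2\,du\le C\Psi_t^2\log p$. Lemma 3.3(b) now gives $\Lambda\prec\Psi_t$, and Lemma 4.1 gives the stated bounds on $g$ and $T$. Thus w.h.p. all the inequalities (8) still hold at time $\tau$. By continuity, $\tau=1$. $\square$

Taking $t=1$ proves the local law in Theorem 2.3. The eigenvector bound follows from $u_\alpha(j)^2\le\eta\operatorname{Im}G_{jj}(\lambda_\alpha+i\eta)$, since $\nu$ is arbitrary.

**6. Proof of bulk universality.** Now $b\ge p^{1/2+\varepsilon}$ and $E$ is fixed. Let $\omega_3=\varepsilon/10$. We choose $\omega_2$ much smaller than $\omega_3$, and then $\omega_1$ much smaller than $\omega_2$. Put
$$t_*=p^{-1+\omega_1},\quad y_1=p^{-1+2\omega_1},\quad y_2=p^{-1+\omega_2},\quad y_2'=p^{-1+2\omega_2},\quad y_3=p^{-1+\omega_3},\quad w=p^{-1+2\omega_3}.$$
For $y\le w$ we have $\Psi(y)^2=1/(py)$. The constant $c_0>0$ below depends only on $\varepsilon$.

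6.1. *Equidistribution of eigenvectors.* Let $P_j=W^{-1/2}X\operatorname{diag}(B_{j1},\dots,B_{jp})$ and $Q_j=P_j^TP_j$. By (9), at $t=1$,
$$\mathcal G_{j'i}=P_jGe_i,\qquad\mathcal G_{j'i'}=P_jGP_i^T-(n\sigma)^{-1}B_{ji}I_n.$$
So Proposition 5.1 gives, for $\operatorname{Re}z$ near $E$ and $y_1\le\operatorname{Im}z\le1$,
$$|G_{jj}-m_j|+|\operatorname{Tr}Q_jG-\mathcal R(m)_j|+\|P_jGe_j\|\prec\Psi(\operatorname{Im}z).\tag{16}$$

For real $\varphi$ on $\mathcal V$, put $O(\varphi)=\sum_j(\varphi_je_je_j^T+\varphi_{j'}Q_j)$. Call $\varphi$ *admissible* if $\varphi=e_{j'}$ or $\|\varphi\|_\infty\le C/p$. Let $\varpi_x=\rho_x(E)/\sum_{j\in[p]}\rho_j(E)$, and define
$$\hat\varphi=\varphi-\langle\varphi,\varpi\rangle\mathbf 1_{[p]},\qquad\hat O=O(\hat\varphi)=O(\varphi)-\langle\varphi,\varpi\rangle I.$$

LEMMA 6.1. *For each admissible $\varphi$, w.h.p.,*
$$\frac1w\int_{E-w}^{E+w}\operatorname{Tr}\big(\hat O\operatorname{Im}G(x+iy_3)\big)^2dx\le\frac{p^{-c_0}}{py_3}.\tag{17}$$

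PROOF. The integrand equals $\operatorname{Tr}(\hat\varphi\operatorname{Im}\mathcal G)^2=\frac12\langle\hat\varphi,T\hat\varphi\rangle-\frac12\operatorname{Re}\operatorname{Tr}(\hat\varphi\mathcal G)^2$. We have $\langle\hat\varphi,\rho(z)\rangle=O(w)$ and $p/b^2\le p^{-2\varepsilon}$. So Lemma 3.3(d) and the three bounds (14), taken with $\nu=\omega_3$, control the first term.

The function $\operatorname{Tr}(\hat\varphi\mathcal G)^2$ is analytic in $z$ and bounded by $\langle|\hat\varphi|,T|\hat\varphi|\rangle\prec1/(p\operatorname{Im}z)$. Move its integral to the other three sides of the rectangle with top edge $\operatorname{Im}z=w$. The integral is then $\prec1/p$, which suffices. $\square$

Let $\Gamma$ be an independent GOE matrix with off-diagonal variance $1/p$.

LEMMA 6.2. *Estimates (16) and (17) remain true for the resolvent $\tilde G$ of $H+\sqrt s\,\Gamma$ when $s\le Ct_*$.*

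PROOF. Condition on $X$. Let $y=\operatorname{Im}z\ge y_1$, and let $A\ge0$ satisfy $\operatorname{Tr}A\operatorname{Im}G\le C$. Realize $\sqrt s\,\Gamma$ as a Brownian motion in $s$, and stop it when $p^{-1}\operatorname{Tr}\tilde G$ or $\operatorname{Tr}A\tilde G$ has changed by $1$. The drift of $\tilde G$ is $p^{-1}(\operatorname{Tr}\tilde G)\tilde G^2+p^{-1}\tilde G^3$. Hence the drift of $A^{1/2}\tilde GA^{1/2}$ has trace norm at most $C/y$. The quadratic variation of this matrix in Hilbert–Schmidt norm, and that of its trace, have rate at most $C/(py^2)$. Therefore
$$|\operatorname{Tr}A(\tilde G-G)|+\|A^{1/2}(\tilde G-G)A^{1/2}\|_{HS}\prec t_*/y\le\Psi(y).$$
Applied to $A$ and to $I/p$, this shows that w.h.p. no stopping occurs.

The choices $A=e_je_j^T$, $Q_j$ and their sum give (16). For (17), take $A=O(|\hat\varphi|)$. Then $\hat O=A^{1/2}NA^{1/2}$ with $\|N\|\le1$, and $\|A^{1/2}(\operatorname{Im}G)A^{1/2}\|_{HS}\prec\Psi(y_3)$. So the integrand changes by $O_\prec(p^{\omega_1}\Psi(y_3)^3)$, which is admissible after decreasing $c_0$. $\square$

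6.2. *Comparison of generators.* Define the matrix martingale $H(t)$ by
$$H(t)_{ij}=(n\sigma)^{-1}\big(B_{ij}Z_i(t)^TZ_j(t)-nt\delta_{ij}\big).$$
It has the law of $tH$. With $m=m(E)$, put
$$\gamma=2p\sum_j\varpi_j\varpi_{j'},\qquad a=-\operatorname{Re}\sum_j\big(\varpi_j\mathcal R(m)_j+\varpi_{j'}m_j-\gamma m_j/p\big).$$
Then $\gamma\asymp1$ and $|a|\le C$. We interpolate by
$$H^u=H(1-u)+\sqrt{\gamma u}\,\Gamma+ua,\qquad0\le u\le t_*.$$
Let $E'$ be uniform on $[E-w/4,E+w/4]$ and independent of everything else. Fix $\mathcal O_1,\dots,\mathcal O_k\in C_c^\infty(\mathbb R)$, and set
$$f_r(x)=\mathcal O_r(p\varrho(E)(x-E')),\qquad\Phi(H)=\prod_{r=1}^k\operatorname{Tr}f_r(H).$$

PROPOSITION 6.3. *If $\omega_1$ is small enough, depending on $k$, then $\mathbf E\Phi(H)-\mathbf E\Phi(H^{t_*})\to0$.*

PROOF. Here $\lambda_\alpha,u_\alpha,G$ refer to $H^u$, and $P_j,Q_j$ are built from $Z(1-u)$. Up to a dilation and a shift of size $O(t_*)$, this is the setting of Lemma 6.2, so (16) and (17) apply. Write $Q_j^{\alpha\beta}=\langle u_\alpha,Q_ju_\beta\rangle$. By (16), w.h.p., $u_\alpha(j)^2+Q_j^{\alpha\alpha}\le Cy_1$ for eigenvalues near $E$, and an interval near $E$ of length $y\ge y_1$ contains at most $Cpy$ eigenvalues.

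Let $\mathcal N=\{\alpha:|\lambda_\alpha-E'|\le y_2'\}$. By (17), the sum of $\langle u_\alpha,\hat Ou_\beta\rangle^2$ over the pairs with $|\lambda_\alpha-E|\le w/2$ and $|\lambda_\alpha-\lambda_\beta|\le y_3$ is at most $Cp^{-c_0}w/p$. Averaging over $E'$ gives
$$\mathbf E\sum_{\alpha,\beta\in\mathcal N}p^2\langle u_\alpha,\hat Ou_\beta\rangle^2\le Cp^{2\omega_2-c_0}.\tag{18}$$

We have $dH(t)=\sum_j(e_j\,dZ_j^TP_j+P_j^TdZ_j\,e_j^T)$. In the eigenbasis, the variance rates of its entries and the covariance rates of its diagonal entries are, respectively,
$$v_{\alpha\beta}=\sum_j\|u_\alpha(j)P_ju_\beta+u_\beta(j)P_ju_\alpha\|^2,\qquad c_{\alpha\beta}=4\sum_ju_\alpha(j)u_\beta(j)Q_j^{\alpha\beta}.$$
Subtract the corresponding GOE values:
$$\hat v_{\alpha\beta}=v_{\alpha\beta}-\gamma(1+\delta_{\alpha\beta})/p,\qquad\hat c_{\alpha\beta}=c_{\alpha\beta}-2\gamma\delta_{\alpha\beta}/p.$$
By Itô's formula, $\partial_u\mathbf E\Phi(H^u)$ is the expectation of a linear combination of
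$$\mathcal A_r=\frac12\sum_{\alpha,\beta}\hat v_{\alpha\beta}\frac{f_r'(\lambda_\alpha)-f_r'(\lambda_\beta)}{\lambda_\alpha-\lambda_\beta}-a\sum_\alpha f_r'(\lambda_\alpha),\qquad\mathcal B_{rs}=\sum_{\alpha,\beta}\hat c_{\alpha\beta}f_r'(\lambda_\alpha)f_s'(\lambda_\beta).$$
The coefficients are products of traces, of size $O(p^{2k\omega_1})$ w.h.p.

Apply (18), first to replace $Q_j^{\alpha\beta}$ by $\varpi_{j'}\delta_{\alpha\beta}$, and then to the diagonal observable $\sum_j\varpi_{j'}e_je_j^T$. With Cauchy–Schwarz and the definition of $\gamma$, this gives
$$\mathbf E\sum_{\alpha,\beta\in\mathcal N}(|\hat v_{\alpha\beta}|+|\hat c_{\alpha\beta}|)\le p^{-1-c_0/4}.\tag{19}$$
So $\mathcal B_{rs}$, and the part of the double sum in $\mathcal A_r$ with both indices in $\mathcal N$, are $O(p^{1-c_0/4})$ in $L^1$. The rest of $\mathcal A_r$ is
$$\sum_\alpha f_r'(\lambda_\alpha)\Big(\sum_{\beta\notin\mathcal N}\frac{\hat v_{\alpha\beta}}{\lambda_\alpha-\lambda_\beta}-a\Big).\tag{20}$$
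Only $O(p^{2\omega_1})$ indices $\alpha$ contribute, and they satisfy $|\lambda_\alpha-E'|\le C/p$.

Put $z=E'+iy_2$. For such $\alpha$ and for $\beta\notin\mathcal N$,
$$\Big|\frac1{\lambda_\alpha-\lambda_\beta}+\operatorname{Re}\frac1{\lambda_\beta-z}\Big|\le Cp^{-\omega_2}\operatorname{Im}\frac1{\lambda_\beta-E'-iy_2'}.$$
Since $v_{\alpha\beta}\le2\sum_j(u_\alpha(j)^2Q_j^{\beta\beta}+Q_j^{\alpha\alpha}u_\beta(j)^2)$, estimate (16) shows that this replacement changes the bracket in (20) by $O(p^{2\omega_1-\omega_2})$. By (19), we may then include the indices $\beta\in\mathcal N$ at a cost $O(p^{-c_0/4})$ in $L^1$. The completed sum is
$$\sum_\beta\frac{\hat v_{\alpha\beta}}{\lambda_\beta-z}=\sum_j\Big(u_\alpha(j)^2\operatorname{Tr}Q_jG+Q_j^{\alpha\alpha}G_{jj}+2u_\alpha(j)(P_ju_\alpha)^TP_jGe_j\Big)-\frac\gamma p\operatorname{Tr}G+O(p^{-\omega_2}).$$
By (16), it equals
$$\sum_j\big(u_\alpha(j)^2\mathcal R(m)_j+Q_j^{\alpha\alpha}m_j-\gamma m_j/p\big)+O_\prec(p^{2\omega_1-\omega_2/2}).$$
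By (18), the real part of the last sum is $-a$, up to $O(p^{-c_0/4})$ in $L^1$. Thus
$$|\partial_u\mathbf E\Phi(H^u)|\le p^{1+C_k\omega_1-\omega_2/2}.$$
Integration over $[0,t_*]$ proves the proposition. $\square$

6.3. *Completion of the proof of Theorem* 2.4. We use Theorem 2.2 of Landon, Sosoe and Yau [14]. Let $V$ be deterministic with $\|V\|\le p^C$, and suppose that its Stieltjes transform satisfies $c\le\operatorname{Im}m_V(x+iy)\le C$ for $|x|\le r$ and $y_0\le y\le10$. Here $p^{-1+c}\le y_0\le p^{-c}$ and $r\le p^{-c}$. Suppose also that $y_0p^c\le s\le p^{-c}r^2$. Then the correlation functions of $V+\sqrt s\,\Gamma$ at energy $0$, rescaled by the density at $0$ of the corresponding free convolution, agree with those of the GOE up to $O(p^{-c'})$ against smooth compactly supported test functions.

By Theorem 2.3, the hypotheses hold w.h.p. for $V=H(1-t_*)+t_*a-E'$, with $s=\gamma t_*$, $y_0=p^{-1+\omega_1/2}$ and $r=p^{-1/10}$. The local law also shows that $\zeta\mapsto m_V(s\zeta)$ maps a disc of radius $p^{-c}$ about $p^{-1}\sum_jm_j(E)$ into its interior. Its fixed point is the Stieltjes transform of the free convolution at $0$. So the density there is $\varrho(E)+O(p^{-c})$. Hence $\mathbf E\Phi(H^{t_*})$, and by Proposition 6.3 also $\mathbf E\Phi(H)$, converges to the corresponding moment of $\mathrm{Sine}_1$.

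It remains to replace $E'$ by $E$. Define $\theta=O(\sigma w)$ by $(1+\theta)(1+\sigma E')=1+\sigma E$. Replacing $X$ by $\sqrt{1+\theta}\,X$ turns $H-E$ into $(1+\theta)(H-E')$. It changes the law of $X$ in total variation by at most
$$C|\theta|\sqrt{np}\le Cw\sqrt{bp}\le Cp^{-\varepsilon/4}.$$
Since $\Phi\prec1$, the limit is unchanged when $E'=E$. Thus all joint moments of smooth compactly supported linear statistics converge, which proves Theorem 2.4. $\square$

**7. Proof of localization.** Let $B$ be the block banding mask. Consider any run of $L$ consecutive blocks, relabeled $1,\dots,L$, and let $H'$ be the restriction of $H$ to it. Write $A_j$ for its diagonal blocks, $C_j$ for its $(j,j+1)$ block, and $H_j$ for its restriction to blocks $j$ and $j+1$.

For an absolute constant $C_0$, the event $\Omega$ that $H$ has norm at most $C_0$ on every pair of adjacent blocks has probability at least $1-pe^{-cb}$. On $\Omega$ we have $\|H\|\le3C_0$. We may assume that $6\sigma(C_0+1)\le1$.

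PROPOSITION 7.1. *Let $|E|\le3C_0$, let $e$ be a coordinate vector in block $L$, and let $\phi=(H'-E)^{-1}e$ have blocks $\phi_j$. Then, with $d=L-k$,*
$$\mathbf P(\|\phi_k\|>e^{-cd/b})\le p^Ce^{-cd/b}+pe^{-cb}.$$

PROOF. The variable $\log\|X\|_{HS}$ is independent of $X/\|X\|_{HS}$, and its density is at most $C\sqrt{np}$. Since $Y$ is homogeneous in $X$ and $1+\sigma E\ge1/2$, it follows that $\mathbf P(\operatorname{dist}(E,\operatorname{spec}H')\le x)\le p^Cx$. Thus $\mathbf E\|\phi\|^{1/2}\le p^C$.

By rotation invariance, the conditional law of $(C_j,A_{j+1})$, given the columns of $X$ in blocks up to $j$, depends only on $A_j$. So $H'$ has density proportional to
$$\frac{\prod_{j=1}^{L-1}w_{2b}(H_j)}{\prod_{j=2}^{L-1}w_b(A_j)},\qquad w_q(N)=\det(I+\sigma N)^{(n-q-1)/2}e^{-n\sigma\operatorname{Tr}N/2}\,\mathbf 1(I+\sigma N>0).\tag{21}$$
For $q\le2b$ and $\|N\|\le C_0+1$, the gradient of $\log w_q$ has operator norm at most $Cb$. Its Hessian is bounded by $Cb$ times the squared Hilbert–Schmidt norm.

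Following [8, 15], set $D_1=A_1-E$ and $D_{j+1}=A_{j+1}-E-C_j^TD_j^{-1}C_j$. The map $(A,C)\mapsto(D,C)$ has Jacobian $1$. Moreover $\phi_L=D_L^{-1}e$ and $\phi_j=-D_j^{-1}C_j\phi_{j+1}$. Put $v_j=\phi_{j+1}/\|\phi_{j+1}\|$ and write
$$C_j=C_j^\perp+e^{r_j}o_jv_j^T,\qquad C_j^\perp v_j=0,\qquad\|o_j\|=1.$$
The vectors $v_j$ are measurable with respect to the $\sigma$-field $\mathcal F$ generated by all $D_j,C_j^\perp,o_j$. So is $\log\|\phi_k\|-\sum_{j\ge k}r_j$. Changing variables successively for $j=L-1,\dots,1$, we see that the conditional density of $(r_j)$ given $\mathcal F$ is proportional to (21) times $\prod_je^{br_j}$.

The matrix $H_j$ involves only $r_{j-1}$ and $r_j$. Fix a parity, and let $\mathcal F'$ be generated by $\mathcal F$ and the $r_j$ of the other parity. Given $\mathcal F'$, the remaining $r_j$ are independent; call their densities $f_j$.

For $k\le j\le L-2$, put
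$$x_j=C_j^TD_j^{-1}C_jv_j=-C_j^T\phi_j/\|\phi_{j+1}\|.$$
Call $j$ *good* if $\|H_j\|,\|H_{j+1}\|\le C_0$ and $\|x_j\|\le5C_0$. Given $\mathcal F'$, for $j$ of the chosen parity this is a condition on $r_j$ alone. On $\Omega$, the index $j$ is good if $\|\phi_j\|\le\|\phi_{j+1}\|$. By row $j+1$ of the equation for $\phi$, it is also good if $\|\phi_{j+2}\|\le\|\phi_{j+1}\|$. Hence one of any two consecutive indices is good. For large $d$, therefore, one of the two parities has at least $d/5$ good indices on $\Omega$.

Increasing $r_j$ by $s$ adds $(e^s-1)C_jv_jv_j^T$ to $C_j$, and adds
$$(e^s-1)(v_jx_j^T+x_jv_j^T)+(e^s-1)^2\langle v_j,x_j\rangle v_jv_j^T$$
to $A_{j+1}$. For good $j$ and $|s|\le1$, the first two derivatives of these increments have bounded trace norm. Consequently, with $s=b^{-1/2}$,
$$f_j(r+s)f_j(r-s)\ge cf_j(r)^2\qquad\text{at every good value }r.$$
Let $q_j$ be the conditional probability that $j$ is good. Integrating the last inequality in the form $f_j(r)\le C(f_j(r+s)+f_j(r-s))$ shows that $r_j$ falls outside any given open interval of length $s$ with conditional probability at least $cq_j$. It follows that
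$$\mathbf E(e^{r_j/2}\mid\mathcal F')\ge(1+cq_j/b)\,\mathbf E(e^{r_j/4}\mid\mathcal F')^2.$$
Multiplying over the chosen parity, we get
$$\mathbf E(\|\phi_k\|^{1/4}\mid\mathcal F')\le\exp\Big(-c\sum_jq_j/b\Big)\,\mathbf E(\|\phi_k\|^{1/2}\mid\mathcal F')^{1/2}.$$
If $\sum_jq_j\ge d/10$, we apply Markov's inequality and the moment bound above. Otherwise, by conditional independence, the probability of $d/5$ good indices of this parity is at most $e^{-cd}$. Summing over the two parities proves the proposition. $\square$

PROOF OF THEOREM 2.5. We pass from fixed energies to eigenvalues by a device familiar from localization theory; compare [7]. Fix a large $D'$ and let $d=\lceil C_{D'}b\log p\rceil$. Let $H^{(k)}$ be the restriction of $H$ to the blocks within distance $d$ of block $k$.

Call $E\in[-3C_0,3C_0]$ *bad for $k$* if it is an eigenvalue of $H^{(k)}$, or if some entry of $(H^{(k)}-E)^{-1}$ between block $k$ and a block at distance exactly $d$ has modulus at least $p^{-D'}$. By Proposition 7.1 and its mirror image, a fixed $E$ is bad with probability at most $p^{-D'}$. Resolvent entries are rational in $E$, of degree at most $p$. So the bad set is a union of at most $p^C$ closed intervals.

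If $|k-k'|>2d$, the bad sets for $k$ and $k'$ are independent. They can meet only if an endpoint of one lies in the other. Hence, with probability at least $1-p^{C-D'}$, no energy is bad for two such blocks. On $\Omega$, if $\lambda_\alpha$ is not bad for $k$, then restricting the eigenvalue equation to the blocks of $H^{(k)}$ bounds $u_\alpha$ on block $k$ by $p^{C-D'}$. Taking $D'$ large completes the proof. $\square$

**8. Concluding comments.**

1. We have treated independent Gaussian coordinates. The general stationary sequences of [2] are not covered. Lemma 4.1 uses only concentration of quadratic forms, but the flow (11) uses Gaussianity. Correlated coordinates would also make the self-energy $\mathcal S$ nondiagonal.

2. Theorems 2.3 and 2.4 hold for every mask in Assumption 2.2, whereas sharpness is proved only for block banding. The rank-one deformation in Section 7 needs full off-diagonal blocks, and for the mask $\mathbf 1(|i-j|\le b)$ these blocks are triangular. We expect Theorem 2.5 to hold for that mask as well, but have not proved it.

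3. Our delocalization and universality results concern the bulk. The fluctuations of the largest eigenvalue of $Y$, and the critical window $b\asymp\sqrt p$, are not addressed here.
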